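\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\psb}{\mathcal{P}_{\mathsf{sb}}}

\title{The Clique Number of a Random Graph\\ Eludes Resolution and Cutting Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest clique of the random graph $\GG(n,1/2)$ has about $2\log n$ vertices, and exhaustive search finds it in time $n^{O(\log n)}$. Jerrum (1992) and Chen, Mossel and Zadik (2022) proved quasi-polynomial lower bounds for one heuristic, the Metropolis process. Whether the same barrier holds for exact methods such as clause learning and branch-and-cut has remained open. In the language of proof complexity, this is the average-case clique problem for general resolution and for cutting planes.

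We solve this problem for both systems. For every constant $C$, with high probability, every resolution or cutting planes proof that $\GG(n,1/2)$ has no clique of size $C\log n$ has length $n^{\Omega(\log n)}$. This is optimal up to the constant in the exponent. The proofs may be arbitrary dags with arbitrary real coefficients, and the clique may be encoded in unary, in binary or as an integer program. We also show the following.
\begin{itemize}
\item Ruling out a $k$-clique in $\GG(n,n^{-2\xi/(k-1)})$ needs length $n^{\Omega(k)}$, for every fixed $\xi>1$ and every large fixed $k$. This answers the main open question of Atserias, Bonacina, de Rezende, Lauria, Nordstr\"om and Razborov (2018), who proved the bound for regular resolution.
\item In $\GG(n,1/2)$ the bound stays superpolynomial up to clique size of order $\log^2 n/\log\log n$.
\item A depth-first exact solver that starts greedily from the empty clique needs time $n^{\Omega(\log n)}$ to reach a planted clique of size $n^\alpha$, for every $\alpha<1$.
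\end{itemize}
\end{abstract}

\section{Introduction}

Finding the largest clique of the Erd\H{o}s--R\'enyi graph $\GG(n,1/2)$ is one of the oldest problems in average-case complexity. With high probability (w.h.p.) this clique has $(2+o(1))\log n$ vertices, where $\log$ has base $2$. The greedy algorithm stops at about half that size, and Karp \cite{Kar76} asked whether any efficient algorithm does better. Listing all cliques takes time $n^{O(\log n)}$, and this order of the exponent has never been improved.

\paragraph{Evidence from restricted algorithms}
A superpolynomial lower bound against all algorithms would separate $\mathsf P$ from $\mathsf{NP}$, so the evidence for hardness comes from restricted families. Jerrum \cite{Jer92} showed that the Metropolis process, from a bad initial state, needs time $n^{\Omega(\log n)}$ to reach a clique of size $(1+\varepsilon)\log n$. Chen, Mossel and Zadik \cite{CMZ25} extended this to the empty initial state for a range of temperatures, and to graphs with a planted clique of size $n^\alpha$ for any $\alpha<1$. They also warned against reading too much into the failure of one heuristic. Broader lower bounds are known for statistical queries \cite{FGR17} and for sum-of-squares relaxations \cite{BHK19}.

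\paragraph{Exact solvers and their certificates}
Maximum cliques are computed in practice by branch-and-bound, by clause learning and by branch-and-cut. These methods keep a large memory and use intricate rules to make their choices. They can nevertheless be studied together, because a run that ends with the answer ``there is no $k$-clique'' is a proof of that statement. Clause learning produces \emph{resolution} proofs \cite{BKS04}, as do several leading clique solvers \cite{ABR21}. Branch-and-cut, with branching on variables and Chv\'atal--Gomory cuts, produces proofs in the stronger system of \emph{cutting planes}. A lower bound on proof length therefore holds for every choice rule, even one that always guesses perfectly.

\paragraph{The clique problem for resolution}
Does resolution need length $n^{\Omega(k)}$ to prove that a random graph has no $k$-clique? This is a long-standing question; see \cite{BGLR12,BGL13,ABR21,REG26}. It was settled for tree-like resolution in \cite{BGL13}. Atserias et al.\ \cite{ABR21} settled it for \emph{regular} resolution, where no variable is resolved twice on a path, and left general resolution as their main open problem. They point out that interpolation, random restrictions and the size--width method all seem to fail there. To our knowledge, no superpolynomial lower bound for $\GG(n,1/2)$ was known for general resolution in the standard unary encoding, or for general cutting planes in any encoding.

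\section{Main Contribution}

Our lower bounds hold for \emph{semantic} cutting planes, in which one may infer any linear inequality that follows over $\{0,1\}$ from two earlier ones. This system contains both resolution and ordinary cutting planes.

\begin{theorem}[Informal version of Theorem \ref{thm:main}]\label{thm:informal}
The following hold w.h.p.\ for semantic cutting planes, and hence for general resolution.
\begin{enumerate}
\item[I.] Proving that $\GG(n,1/2)$ has no $k$-clique needs length $n^{\Omega(\log^2n/k)}$, for $k\le c\log^2n/\log\log n$ and an absolute constant $c>0$. In particular, it needs length $n^{\Omega(\log n)}$ when $k=O(\log n)$.
\item[II.] Fix $\xi>1$ and let $k_0(\xi)\le k\le 2\log n$. Proving that $\GG(n,n^{-2\xi/(k-1)})$ has no $k$-clique needs length $n^{\Omega(k/\xi^2)}$.
\end{enumerate}
Both bounds remain true after arbitrary edges are added to the graph.
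\end{theorem}

Exhaustive search gives resolution proofs of length $n^{O(k)}$. So Part II, and Part I for $k=O(\log n)$, are tight up to the constant in the exponent. The last sentence of the theorem covers planted instances: for $k$ in the range of Part I, proving that a planted $k$-clique is a maximum clique needs length $n^{\Omega(\log^2n/k)}$.

The bound also holds simultaneously below every node of a backtracking search, down to depth $(1-\eta)\log n$. This gives a counterpart of the result of \cite{CMZ25} for exact solvers.

\begin{theorem}[Informal version of Theorems \ref{thm:backtrack} and \ref{thm:planted}]
Fix $\eta,\alpha\in(0,1)$. The following hold w.h.p.
\begin{enumerate}
\item[I.] In $\GG(n,1/2)$, for every clique $U$ with $|U|\le(1-\eta)\log n$ and every $k=O(\log n)$, proving that $U$ does not extend to a $k$-clique needs length $n^{\Omega(\log n)}$.
\item[II.] Plant a clique of size $\lfloor n^\alpha\rfloor$. A depth-first solver whose first descent is greedy, and which closes nodes by cutting planes proofs, needs time $n^{\Omega(\log n)}$ to reach a single planted vertex.
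\end{enumerate}
\end{theorem}

These are lower bounds on certificates. They do not exclude a heuristic that finds a large clique without proving anything, and they do not locate the conjectured $\sqrt n$ threshold for planted clique.

\subsection{Further Comparison with Related Work}

\paragraph{Resolution}
Earlier average-case bounds for general resolution in the unary encoding concern large cliques in very dense graphs. They are $\exp(n^{\Omega(1)})$ for $k\gg n^{5/6}$ \cite{BIS07} and $2^{\Omega(k^{1-\varepsilon})}$ for $k<n^{1/3}$ \cite{Pan21}. Atserias \cite{Ats26} recently obtained $n^{\Omega(k)}$ in the worst case, for graphs built from hard $3$-CNF formulas. For the binary encoding, an optimal average-case bound is due to Lauria, Pudl\'ak, R\"odl and Thapen \cite{LPRT17}. The regular resolution bound of \cite{ABR21} also covers edge densities tending to $1$, where we do not obtain tight bounds.

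\paragraph{Other proof systems}
De Rezende, Engstr\"om, Ghannane, Janett and Riazanov \cite{REG26} proved cutting planes lower bounds for the binary encoding on very dense random graphs. They ask for bounds at lower densities, and name tree-like cutting planes as the next target for the unary encoding. Theorem \ref{thm:informal} provides both, without the tree-like restriction. Superpolynomial bounds for tree-like semantic systems with bounded line size appear in \cite{REGR26}. Optimal bounds for Sherali--Adams with bounded coefficients appear in \cite{RPR23}, where $k$ may be a small power of $n$.

\paragraph{Methods}
Our argument has the shape of bottleneck counting \cite{HC99,Sok24} and of dag-like lifting \cite{GGKS20}: delete exceptional inputs line by line, then walk from the contradiction to an axiom. Many-party communication was applied to cutting planes in \cite{BW25}. Spread measures are the blockwise-dense sources of \cite{GLM16}; see also \cite{ALWZ21}. Lemmas \ref{lem:inherit} and \ref{lem:count} are analogues, for a graph, of extractor lemmas used in lifting \cite{GLM16,CFK21}. Bounding Fourier characters of a random graph through vertex covers follows \cite{RPR23}. The main new step is Lemma \ref{lem:core}, together with the way the walk uses it. Its greedy selection resembles balanced supersaturation \cite{MS16}, and the walk avoids forbidden sets with a potential of Erd\H{o}s--Selfridge type \cite{ES73}.

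\section{Proof Techniques and Intuitions}

We describe the case of $\GG(n,1/2)$ with $k=3\log n$. Split the vertices into $k$ blocks. A choice of one vertex per block is a candidate clique, and each line of a refutation is violated by some set of candidates. We walk from the last line towards the axioms while holding a set of candidates that all violate the current line. If our candidates never share a non-edge, the walk never reaches an axiom, which is a contradiction.

\subsection{Many Parties and Small Cores}

We divide the blocks among $m$ parties, where $m$ is a large constant. Each party then has so few blocks that it contains many cliques, and each of these has many common neighbors. With two parties the second property would fail.

Party $j$ holds a family $F_j$ of its own cliques, and our candidates are the unions of one member of each family. All members of $F_j$ contain a \emph{core} $K_j$ of at most $t$ vertices, where $t$ is a small multiple of $\log n$. Outside the core the family is \emph{spread}: a given set of $i$ other vertices lies in at most about an $n^{-0.99i}$ fraction of the members. Every member of $F_j$ is adjacent to the cores of all other parties. The vertices common to all candidates are then exactly the core vertices, and these form a clique.

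\subsection{Replacing a Core}

The walk may be very long, so cores cannot simply accumulate. After each step, each party must be able to obtain a new family with a new small core. For this we would like to delete in advance every clique $x$ that admits no such family.

The difficulty is that the new family has to be adjacent to the union $R$ of the other cores. For one fixed $R$, only an $n^{-\Omega(t)}$ fraction of the cliques $x$ is bad. But there are about $n^{(m-1)t}$ choices of $R$, and the union bound fails by a large constant factor in the exponent.

\subsection{Packing the Bad Pairs}

In place of the union bound, we take a maximal collection of bad pairs $(x,R)$ in which no pair of subsets $K\subseteq x$, $W\subseteq R$ occurs too often. The capacity of $(K,W)$ shrinks by a factor $n^{0.99}$ for each vertex of $K$, but only by $n^{0.96}$ for each vertex of $W$.

Suppose that $(K,W)$ reaches its capacity. Among the pairs containing it, both $x\setminus K$ and $R\setminus W$ are spread. In a random graph, a spread family stays spread inside the common neighborhood of a typical member of another spread family. So $K$ would be a valid core for one of these bad pairs, unless $|K|>t$. If $|K|>t$, counting cliques shows that $|W|$ is at least a constant fraction of $|K|$. The gap between $0.96$ and $0.99$ then makes the sets $K\cup W$ so rare that the walk can avoid all of them, for all lines of the refutation at once.

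\section{Organization of Main Body}

Section \ref{sec:prelim} defines the proof system, states the one property of the random graph that we need, and fixes the parameters. Section \ref{sec:main} proves the length lower bound. Section \ref{sec:backtrack} applies it to backtracking and planted cliques. Two routine estimates are proved in the Appendix.

\section{Getting Started}\label{sec:prelim}

Let $V$ be a set of $n$ vertices, partitioned into \emph{blocks} $V_1,\dots,V_k$ whose sizes differ by at most one. A \emph{transversal} is a set with exactly one vertex in each block.

\subsection{Clique Formulas and Refutations}

A \emph{$k$-clique formula} of a graph $G$ on $V$ is any one of the following systems of constraints on $0/1$ variables.
\begin{itemize}
\item \emph{Integer program:} $\sum_v z_v\ge k$, and $z_u+z_v\le1$ for each non-edge $\{u,v\}$.
\item \emph{Block encoding:} the clauses $\bigvee_{v\in V_i}z_v$ for each $i$, and $\neg z_u\vee\neg z_v$ for all distinct $u,v$ that are non-adjacent or lie in one block.
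\item \emph{Unary encoding:} $z_{i,v}$ says that the $i$-th member of the clique is $v$. The clauses say that each $i$ has exactly one member, and forbid each choice of equal or non-adjacent vertices for two members.
\item \emph{Binary encoding:} the $i$-th member is named by $\lceil\log n\rceil$ bits. The clauses forbid unused names, and each choice of equal or non-adjacent vertices for two members.
\end{itemize}
We read clauses as linear inequalities. A \emph{refutation} (in semantic cutting planes \cite{FHL16}) is a sequence of linear inequalities with real coefficients, ending with $0\ge1$. Each line is a constraint of the formula, or holds at every $0/1$ point, or holds at every $0/1$ point that satisfies some two earlier lines. The \emph{length} is the number of lines.

Resolution and ordinary cutting planes are special cases. So is branching on variables, because over $\{0,1\}$ the statement ``this partial assignment implies this inequality'' is itself a linear inequality.

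\begin{definition}[Threshold dag]
A \emph{threshold dag} for $G$ of size $S$ is a sequence $B_1,\dots,B_S$ of sets of transversals such that:
\begin{enumerate}
\item[(1)] $B_\ell=\{Q: f_\ell(Q)>\beta_\ell\}$ for some $f_\ell:V\to\R$ and $\beta_\ell\in\R$, where $f_\ell(Q)=\sum_{v\in Q}f_\ell(v)$;
\item[(2)] $B_S$ contains all transversals;
\item[(3)] each $B_\ell$ either lies in $B_{\ell'}\cup B_{\ell''}$ for some $\ell',\ell''<\ell$, or is a \emph{leaf}. A leaf is a set that is empty or whose members all contain one fixed non-edge of $G$.
\end{enumerate}
\end{definition}

\begin{fact}\label{fact:dag}
Let $G\subseteq G'$ be graphs on $V$. A refutation of length $S$ of a $k$-clique formula of $G'$ gives a threshold dag for $G$ of size $S$.
\end{fact}

\begin{proof}
A transversal $Q$ defines an assignment in which the $i$-th member of the clique is the vertex of $Q$ in $V_i$. In each encoding, every variable depends on the vertex of $Q$ in a single block. So every linear form in the variables can be written as $\sum_{v\in Q}f(v)$. Let $B_\ell$ be the set of transversals that violate line $\ell$. Constraints of the formula and tautologies give leaves, since non-edges of $G'$ are non-edges of $G$. A transversal that violates a derived line violates one of its two premises.
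\end{proof}

\subsection{Random Graphs and Small Bias}

Let $b\ge1$ be an integer, and put $p=2^{-b}$ and $L=(\log n)/b$, so that $p^{-L}=n$. Until the end of Section \ref{sec:main} we assume
\begin{equation}\label{eq:range}
L\ge2,\qquad 1\le k\le c_0L^2/\log L,
\end{equation}
where $c_0>0$ is a sufficiently small absolute constant. Then $L$ and $n\ge 2^L$ exceed any absolute constant that we need, and $k\le\log^2n$. We use these facts without comment.

A \emph{labeling} is a symmetric map $g:V\times V\to\F_2^b$ with $g(v,v)=0$. Its graph $G_g$ joins distinct vertices $u,v$ when $g(u,v)=0$. For a uniformly random labeling, $G_g$ has law $\GG(n,p)$. For sets $x,y\subseteq V$ we write $x\sim y$ if $g(u,v)=0$ for all $u\in x$ and $v\in y$.

\begin{definition}[Small-Bias Property $\psb$]
For $\lambda:V\to\F_2^b$ let $\chi_\lambda(w)=(-1)^{\sum_u\langle\lambda_u,g(u,w)\rangle}$. The labeling satisfies $\psb$ if
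\[
\bigl|\E_{w\in V_i}\chi_\lambda(w)\bigr|\le n^{-1/3}
\]
for every block $V_i$ and every nonzero $\lambda$ supported on at most $L$ vertices.
\end{definition}

Averaging over the blocks gives the same bound for $w$ uniform in $V$.

\begin{lemma}\label{lem:sb}
A uniformly random labeling satisfies $\psb$ with probability at least $1-\exp(-n^{1/4})$.
\end{lemma}

The proof is in the Appendix.

\subsection{Spread Families}

\begin{definition}
A nonnegative measure $\mu$ on subsets of $V$ is \emph{$\sigma$-spread} if
\[
\mu(\{x:T\subseteq x\})\le n^{-\sigma|T|}\qquad\text{for all }T\subseteq V.
\]
In particular, its total mass $|\mu|$ is at most $1$. A family of sets of equal size is \emph{$\sigma$-spread} if it carries a $\sigma$-spread probability measure. A family $F$ is \emph{$\sigma$-spread over $K$} if all its members contain $K$ and $\{x\setminus K:x\in F\}$ is $\sigma$-spread.
\end{definition}

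The following is immediate from the definition.

\begin{fact}\label{fact:spread}
Let the random set $x$ have a $\sigma$-spread law. Conditioned on an event of probability at least $1/M$, it has a $(\sigma-\log_nM)$-spread law. Any random subset of $x$ has a $\sigma$-spread law.
\end{fact}

\subsection{Parties and Parameters}

We make no attempt to optimize constants. Let $a$ be the largest even integer at most $10^{-4}L$.

\begin{lemma}\label{lem:cliques}
Assume $\psb$. Choose $s\le a$ blocks, and let $\Omega$ be the set of cliques of $G_g$ that consist of one vertex from each of them. Then $\Omega$ is nonempty and its uniform measure is $0.999$-spread. In particular, $|\Omega|\ge n^{0.999s}$.
\end{lemma}

This proof is also in the Appendix. If $k<a$, the lemma gives a transversal that is a clique. It lies in no leaf, so no threshold dag exists. We therefore assume $k\ge a$, and set
\[
m=\lceil k/a\rceil,\qquad r=\lfloor10^{-7}L\rfloor,\qquad t=\lfloor r/m\rfloor,\qquad \Delta=10^{-4}t.
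\]
Since $m\le 2k/a$, we have $r/m\ge4\cdot10^{-12}L^2/k$. Together with \eqref{eq:range}, this gives
\begin{equation}\label{eq:params}
t\ge10^{-12}L^2/k\ge\log L,\qquad \Delta\ge1,\qquad \log_n(20a)\le t/L,\qquad mt\le r\le10^{-7}L.
\end{equation}
Divide the blocks as evenly as possible into $m$ groups, called \emph{parties}. Each party has between $a/2$ and $a$ blocks. Let $P_j$ be the set of vertices of party $j$, and let $\Omega_j$ be the set of cliques that consist of one vertex from each of its blocks. Finally, fix three exponents just below $0.99$:
\[
\sigma_0=0.99-10^{-6},\qquad\sigma_1=0.99-2\cdot10^{-6},\qquad\tau=0.99-10^{-5}.
\]

\section{Quasi-polynomial Length of Refutations}\label{sec:main}

\subsection{Our Result}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $0<p\le1/2$ and $L=\log n/\log(1/p)$. Suppose that $L\ge2$ and $1\le k\le cL^2/\log L$, and let $G$ be drawn from $\GG(n,p)$. With probability at least $1-\exp(-n^{1/4})$, for every graph $G'\supseteq G$ on the same vertices, every refutation of a $k$-clique formula of $G'$ has length at least
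\[
n^{cL^2/k}.
\]
\end{theorem}

Theorem \ref{thm:informal} is the case $L=\log n$ and the case $L=(k-1)/(2\xi)$. We deduce Theorem \ref{thm:main} from a deterministic statement.

\begin{theorem}\label{thm:dag}
In the setting of Section \ref{sec:prelim}, if $g$ satisfies $\psb$, then every threshold dag for $G_g$ has size greater than $n^{\Delta/2}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $b=\lceil\log(1/p)\rceil$, and couple $G$ with a uniform labeling so that $G_g\subseteq G$. Replacing $p$ by $2^{-b}$ decreases $L$ by a factor of at most $2$, so \eqref{eq:range} holds if $c$ is small. Now apply Lemma \ref{lem:sb}, Fact \ref{fact:dag}, Theorem \ref{thm:dag} and \eqref{eq:params}.
\end{proof}

For the rest of this section we assume $\psb$.

\subsection{Key Lemmas}

The first lemma says that spreadness passes to common neighborhoods with very little loss.

\begin{lemma}[``Inheritance Lemma'']\label{lem:inherit}
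Let $0\le s,h\le a$ and $\sigma\ge0.96$. Let $F$ be a $\sigma$-spread family of $s$-sets, and let $H$ be a $0.95$-spread family of $h$-sets. Then there is $y\in H$ such that $\{x\in F:x\sim y\}$ is $\bigl(\sigma-(2h+t)/L\bigr)$-spread.
\end{lemma}

The second lemma supplies new cores. Fix a party $j$, a set $X\subseteq\Omega_j$ and a function $f:\Omega_j\to\R$. A \emph{pair} $(x,R)$ consists of $x\in X$ and $R\subseteq V\setminus P_j$ with $|R|\le r$ and $x\sim R$. The pair is \emph{good} if there is $K\subseteq x$ with $|K|\le t$ such that the family
\begin{equation}\label{eq:good}
\{x'\in X:\ K\subseteq x',\ x'\sim R,\ f(x')\ge f(x)\}
\end{equation}
is $\sigma_0$-spread over $K$. Otherwise the pair is \emph{bad}.

\begin{lemma}[``Core Lemma'']\label{lem:core}
For all $j$, $X$ and $f$ there are a set $E\subseteq X$ and a family $\DD$ of vertex sets, each of size at most $2a$, such that
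\[
|E|\le n^{-\Delta}|\Omega_j|,\qquad\sum_{D\in\DD}n^{-\tau|D|}\le n^{-\Delta},
\]
and for every bad pair $(x,R)$, either $x\in E$ or $x\cup R$ contains a member of $\DD$.
\end{lemma}

We prove these two lemmas in Sections \ref{sec:inherit} and \ref{sec:core}. The third lemma shows how to avoid the members of $\DD$. Given any family $\DD$ of sets of size at most $2a$, put
\[
\wt(T)=\sum_{D\in\DD:\,D\supseteq T}n^{-\tau|D\setminus T|},
\]
and call a set $R$ \emph{safe} if $\wt(T)<1$ for all $T\subseteq R$. Subsets of safe sets are safe. A safe set contains no member of $\DD$, because $\wt(D)\ge1$ for $D\in\DD$.

\begin{lemma}\label{lem:safe}
Let $R$ be safe with $|R|\le r$, and let the random set $y$ have a $\sigma_1$-spread law. Then $R\cup y$ is safe with probability at least $1/2$.
\end{lemma}

\begin{proof}
If $R\cup y$ is not safe, then $\wt(T\cup Y)\ge1$ for some $T\subseteq R$ and some nonempty $Y\subseteq y\setminus R$. The probability of this is at most
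\begin{align*}
\sum_{T\subseteq R}\ \sum_{\emptyset\ne Y\subseteq V\setminus R}n^{-\sigma_1|Y|}\wt(T\cup Y)
&\le\sum_{T\subseteq R}\ \sum_{D\in\DD:\,D\supseteq T}n^{-\tau|D\setminus T|}\sum_{\emptyset\ne Y\subseteq D\setminus T}n^{-(\sigma_1-\tau)|Y|}\\
&\le2^r\Bigl(\bigl(1+n^{-(\sigma_1-\tau)}\bigr)^{2a}-1\Bigr).
\end{align*}
This is at most $1/2$, since $2^r\le n^{10^{-7}}$, $\sigma_1-\tau=8\cdot10^{-6}$ and $a\le\log n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dag}, given Lemmas \ref{lem:inherit} and \ref{lem:core}}

Suppose that $B_1,\dots,B_S$ is a threshold dag for $G_g$ with $S\le n^{\Delta/2}$.

We first delete exceptional cliques. For each party $j$, let $X_j^1=\Omega_j$. For $\ell=1,\dots,S$ in turn, apply Lemma \ref{lem:core} to $X_j^\ell$ and $f_\ell$ to obtain $E_j^\ell$ and $\DD_j^\ell$, and put $X_j^{\ell+1}=X_j^\ell\setminus E_j^\ell$. Thus
\begin{equation}\label{eq:nested}
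X_j^\ell\subseteq X_j^{\ell'}\setminus E_j^{\ell'}\qquad\text{whenever }\ell'<\ell.
\end{equation}
We define safety with respect to the union $\DD$ of all the families $\DD_j^\ell$. The empty set is safe, since $\wt(\emptyset)\le mSn^{-\Delta}<1$. Also $|X_j^S|\ge|\Omega_j|/2$.

A \emph{position} consists of a core $K_j\subseteq P_j$ and a family $F_j\subseteq\Omega_j$ for each party $j$, such that:
\begin{enumerate}
\item[(P1)] $|K_j|\le t$, and $F_j$ is $\sigma_1$-spread over $K_j$;
\item[(P2)] $x\sim K_i$ for all $x\in F_j$ and all $i\ne j$;
\item[(P3)] $K_1\cup\dots\cup K_m$ is safe.
\end{enumerate}
The position is \emph{inside} $B_\ell$ if $x_1\cup\dots\cup x_m\in B_\ell$ for all choices of $x_j\in F_j$. Put $\delta=3t/L$. By \eqref{eq:params},
\begin{equation}\label{eq:slack}
\sigma_0-2m\delta\ge\sigma_1.
\end{equation}
Call $\ell$ \emph{alive} if there is a position inside $B_\ell$ in which each $F_j$ is contained in $X_j^\ell$ and is $(\sigma_0-m\delta)$-spread over $K_j$.

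The index $S$ is alive. To see this, take $K_j=\emptyset$ and $F_j=X_j^S$, and use Lemma \ref{lem:cliques} and Fact \ref{fact:spread}. The next two claims show that there is no smallest alive index. This contradiction proves the theorem.

\begin{claim}
If $\ell$ is alive, then $B_\ell$ is not a leaf.
\end{claim}

\begin{proof}
Take a position inside $B_\ell$. Spread families are nonempty, so $B_\ell$ is nonempty. Suppose that distinct vertices $u\in P_i$ and $v\in P_j$ lie in every member of $B_\ell$. Then $u$ lies in every member of $F_i$, so $u\in K_i$ by (P1). Likewise $v\in K_j$. If $i=j$, then $u$ and $v$ lie in a common clique. If $i\ne j$, they are adjacent by (P2). In both cases $\{u,v\}$ is an edge.
\end{proof}

\begin{claim}
If $\ell$ is alive and $B_\ell\subseteq B_{\ell'}\cup B_{\ell''}$ with $\ell',\ell''<\ell$, then $\ell'$ or $\ell''$ is alive.
\end{claim}

\begin{proof}
We start from a position that shows $\ell$ to be alive, and modify it in two steps.

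\medskip\noindent\emph{Step 1: choosing a premise.}
Let $\mu_j$ be a probability measure on $F_j$ that witnesses its spreadness. Call $x\in F_j$ \emph{$f$-high} if $\mu_j(\{x':f(x')\ge f(x)\})<1/3$. The $f$-high members have total measure less than $1/3$, as one sees from the one with the least value of $f$. So there is $x_j\in F_j$ that is neither $f_{\ell'}$-high nor $f_{\ell''}$-high.

The union of the $x_j$ lies in $B_\ell$, so without loss of generality it lies in $B_{\ell'}$. Replace each $F_j$ by $\{x\in F_j:f_{\ell'}(x)\ge f_{\ell'}(x_j)\}$. The new position is inside $B_{\ell'}$. By Fact \ref{fact:spread}, each spread exponent has dropped by at most $\log_n3\le\delta$.

\medskip\noindent\emph{Step 2: renewing the families.}
We \emph{renew} the parties $j=1,\dots,m$ in order. Renewing party $j$ will produce a position inside $B_{\ell'}$ with two properties:
\begin{itemize}
\item $F_j$ is contained in $X_j^{\ell'}$ and is $\sigma_0$-spread over a new core;
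\item every other party keeps its core and passes to a subfamily, whose spread exponent drops by at most $\delta$.
\end{itemize}
All exponents then stay at least $\sigma_0-2m\delta$ throughout, so (P1) is maintained by \eqref{eq:slack}. At the end, each family has been restricted at most $m-1$ times since its own renewal. Hence $\ell'$ is alive.

It remains to renew party $j$. Its current family is a subfamily of its initial one, so $F_j\subseteq X_j^\ell$. Let $R=\bigcup_{i\ne j}K_i$, and draw $x\in F_j$ so that $x\setminus K_j$ has a $\sigma_1$-spread law. The set $R\cup K_j$ is safe and has size at most $mt\le r$. By Lemma \ref{lem:safe}, $R\cup x$ is safe with probability at least $1/2$. Call such an $x$ \emph{eligible}.

Let $x$ be eligible. Then $x\sim R$ by (P2), and $x\in X_j^{\ell'}\setminus E_j^{\ell'}$ by \eqref{eq:nested}. Moreover, $x\cup R$ contains no member of $\DD_j^{\ell'}$. By Lemma \ref{lem:core}, the pair $(x,R)$ is good for $X_j^{\ell'}$ and $f_{\ell'}$. Fix a set $K(x)\subseteq x$ that shows this, and let $F(x)$ be the corresponding family \eqref{eq:good}. For $i\ne j$ put
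\[
F_i(x)=\{x'\in F_i:x'\sim K(x)\}=\{x'\in F_i:(x'\setminus K_i)\sim(K(x)\setminus K_j)\}.
\]
The two descriptions agree because $x'\sim K_j$ and $K_i\sim x$, both by (P2).

Let $\sigma^{(i)}\ge\sigma_1$ be the current spread exponent of $F_i$. Say that $x$ \emph{harms} $i$ if $F_i(x)$ is not $(\sigma^{(i)}-\delta)$-spread over $K_i$. Suppose that every eligible $x$ harms some party. Then there are $i\ne j$ and $0\le h\le t$ for which the event
\[
x\text{ is eligible},\qquad x\text{ harms }i,\qquad|K(x)\setminus K_j|=h
\]
has probability at least $1/(2m(t+1))$. By Fact \ref{fact:spread}, the sets $K(x)\setminus K_j$ arising in this event form a $0.95$-spread family $H$. Apply Lemma \ref{lem:inherit} to $\{x'\setminus K_i:x'\in F_i\}$ and $H$. Since $(2h+t)/L\le\delta$, some $x$ in the event does not harm $i$, a contradiction.

So we may fix an eligible $x$ that harms no party. Replace $(K_j,F_j)$ by $(K(x),F(x))$, and replace $F_i$ by $F_i(x)$ for each $i\ne j$. The spread exponents are as promised. Property (P2) holds by the definitions of $F(x)$ and $F_i(x)$. Property (P3) holds because $R\cup K(x)\subseteq R\cup x$. Finally, $x$ belonged to the old family $F_j$, and every $x'\in F(x)$ has $f_{\ell'}(x')\ge f_{\ell'}(x)$. So the new position is still inside $B_{\ell'}$.
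\end{proof}

\subsection{Proof of Lemma \ref{lem:inherit}}\label{sec:inherit}

We first show that two spread measures span the expected number of complete bipartite graphs.

\begin{lemma}\label{lem:count}
Let $0\le s,s'\le2a$. Let $\mu$ and $\nu$ be $0.95$-spread measures on $s$-sets and on $s'$-sets respectively. Then
\[
\Bigl|\,p^{-ss'}\sum_{x\sim y}\mu(x)\nu(y)-|\mu|\,|\nu|\,\Bigr|\le0.1.
\]
\end{lemma}

\begin{proof}
List the elements of each set in increasing order, as $x=(x_i)_{i\in I}$ and $y=(y_j)_{j\in J}$. Fourier expansion on $\F_2^b$ gives
\[
p^{-ss'}\one[x\sim y]=\sum_{\Lambda\in(\F_2^b)^{I\times J}}\phi_\Lambda(x,y),\qquad
\phi_\Lambda(x,y)=\prod_{i\in I,\,j\in J}(-1)^{\langle\Lambda_{ij},g(x_i,y_j)\rangle}.
\]
Put $\Phi_\Lambda=\sum_{x,y}\mu(x)\nu(y)\phi_\Lambda(x,y)$. Then $\Phi_0=|\mu|\,|\nu|$, and we must bound the other terms.

Fix $\Lambda\ne0$. Its support is a bipartite graph on $I$ and $J$. Let $q\ge1$ be its matching number. By K\H{o}nig's theorem it has a vertex cover $I_0\cup J_0$ of size $q$, with $I_0\subseteq I$ and $J_0\subseteq J$. The roles of $x$ and $y$ are symmetric, so we may assume $|J_0|\ge q/2$. Each edge of a maximum matching contains exactly one vertex of the cover. Hence there is an injection $\pi:J_0\to I\setminus I_0$ with $\Lambda_{\pi(j)j}\ne0$ for all $j\in J_0$.

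For $z\in V^{I_0}$ and $w\in V^{J_0}$ define
\[
\psi(x,w)=\prod_{j\in J_0}\ \prod_{i\notin I_0}(-1)^{\langle\Lambda_{ij},g(x_i,w_j)\rangle},\qquad
\Psi(z,w)=\sum_{x:\,x_{I_0}=z}\mu(x)\psi(x,w).
\]
Since $I_0\cup J_0$ is a cover, $\phi_\Lambda(x,y)$ equals $\psi(x,y_{J_0})$ times a sign that depends only on $x_{I_0}$ and $y$. Let $w$ be uniform in $V^{J_0}$. The spreadness of $\nu$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:cs}
|\Phi_\Lambda|\le\sum_y\nu(y)\sum_z|\Psi(z,y_{J_0})|
\le n^{0.05|J_0|}\Bigl(n^{|I_0|}\sum_z\E_w\Psi(z,w)^2\Bigr)^{1/2}.
\end{equation}
Expanding the square,
\[
\sum_z\E_w\Psi(z,w)^2=\sum_{x,x':\,x_{I_0}=x'_{I_0}}\mu(x)\mu(x')\,\E_w[\psi(x,w)\psi(x',w)].
\]
The last expectation is a product over $j\in J_0$. Its $j$-th factor is $\E_{w_j}\chi_\lambda(w_j)$ for some $\lambda$ supported on $x\cup x'$, a set of size at most $4a\le L$. If $x'_{\pi(j)}\notin x$, then $\lambda$ takes the nonzero value $\Lambda_{\pi(j)j}$ at that vertex. So by $\psb$ the $j$-th factor has absolute value at most $n^{-1/3}+\one[x'_{\pi(j)}\in x]$.

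Fix $x$ and a subset $J'\subseteq J_0$. The sets $x'$ with $x'_{I_0}=x_{I_0}$ and $x'_{\pi(j)}\in x$ for all $j\in J'$ have $\mu$-measure at most $(2a)^{|J'|}n^{-0.95(|I_0|+|J'|)}$. Multiplying out the product and summing over $J'$, we obtain
\[
\sum_z\E_w\Psi(z,w)^2\le n^{-0.95|I_0|}\bigl(n^{-1/3}+2an^{-0.95}\bigr)^{|J_0|}\le n^{-0.95|I_0|}\bigl(2n^{-1/3}\bigr)^{|J_0|}.
\]
Together with \eqref{eq:cs} and $|J_0|\ge q/2$, this gives
\[
|\Phi_\Lambda|\le2^qn^{q/20-q/12}=\bigl(2n^{-1/30}\bigr)^q.
\]

There are at most $(4a)^q$ possible covers of size $q$, and each meets at most $2aq$ entries of $\Lambda$. So at most $(4a\cdot2^{2ab})^q\le(4an^{0.0002})^q$ matrices $\Lambda$ have matching number $q$. Therefore
\[
\sum_{\Lambda\ne0}|\Phi_\Lambda|\le\sum_{q\ge1}\bigl(8an^{0.0002-1/30}\bigr)^q\le0.1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:inherit}]
Let $\mu$ and $\nu$ be probability measures that witness the spreadness of $F$ and $H$, and draw $y$ from $\nu$. Put
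\[
\mu_y(x)=p^{-sh}\mu(x)\one[x\sim y],\qquad\rho=n^{-\sigma}p^{-2h}=n^{-\sigma+2h/L}.
\]
By Lemma \ref{lem:count}, $\E_y|\mu_y|\ge0.9$.

We next bound the overlap of two samples from $\mu_y$. Fix a set $I'\subseteq\{1,\dots,s\}$ of $i$ positions, and write $x_{I'}$ for the elements of $x$ in those positions. Restrict the measure $n^{\sigma i}\mu\times\mu$ to the $(x,x')$ with $x\cap x'=x_{I'}$, and push it forward under $(x,x')\mapsto x\triangle x'$. The result is a measure on sets of size $2(s-i)$.

This measure is $0.95$-spread. Indeed, if $T\subseteq x\triangle x'$, then $T$ splits into $T_1\subseteq x$ and $T_2\subseteq x'\setminus x$. The sets $x\supseteq T_1$ have measure at most $n^{-\sigma|T_1|}$. Given $x$ disjoint from $T_2$, the sets $x'\supseteq x_{I'}\cup T_2$ have measure at most $n^{-\sigma(i+|T_2|)}$. Summing over the splittings, the supersets of $T$ get mass at most $2^{|T|}n^{-\sigma|T|}\le n^{-0.95|T|}$.

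If $x\sim y$ and $x'\sim y$, then $(x\triangle x')\sim y$. So Lemma \ref{lem:count} gives
\[
\E_y\sum_{x,x':\,x\cap x'=x_{I'}}\mu_y(x)\mu_y(x')\le p^{-2sh}\cdot n^{-\sigma i}\cdot2p^{2(s-i)h}=2\rho^i.
\]
Write $M_y(T)=\mu_y(\{x:T\subseteq x\})$. For $1\le q\le s$ it follows that
\begin{align*}
\E_y\sum_{|T|=q}M_y(T)^2
&=\E_y\sum_{x,x'}\mu_y(x)\mu_y(x')\binom{|x\cap x'|}{q}\\
&\le\sum_{i=q}^s\binom si\binom iq2\rho^i
=2\binom sq\rho^q(1+\rho)^{s-q}\le\frac{3(a\rho)^q}{q!}.
\end{align*}

Call a nonempty set $T$ \emph{heavy} for $y$ if $M_y(T)>(10a\rho)^{|T|}$. The $\mu_y$-mass of the sets $x$ that contain a heavy set is at most $\sum_{T\ne\emptyset}M_y(T)^2(10a\rho)^{-|T|}$. The expectation of this sum is at most $3(e^{0.1}-1)<0.4$. Hence, for some $y\in H$, the sets $x$ that contain no heavy set have $\mu_y$-mass at least $1/2$.

Restrict $\mu_y$ to these sets and normalize. We obtain a probability measure on $\{x\in F:x\sim y\}$ that gives the supersets of each $T$ probability at most $(20a\rho)^{|T|}$. By \eqref{eq:params}, $20a\rho\le n^{-\sigma+(2h+t)/L}$.
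\end{proof}

\subsection{Proof of Lemma \ref{lem:core}}\label{sec:core}

Write $\Omega=\Omega_j$, and let $s\ge a/2$ be the number of blocks of party $j$. For $K\subseteq P_j$ and $W\subseteq V\setminus P_j$ define the \emph{capacity}
\[
\theta(K,W)=|\Omega|\,n^{-\Delta-0.99|K|-0.96|W|}.
\]
If $|K|\le s$ and $|W|\le r$, then Lemma \ref{lem:cliques} gives
\begin{equation}\label{eq:capacity}
\theta(K,W)\ge n^{0.009s-\Delta-r}\ge n^{0.0045a-2r}\ge n.
\end{equation}

For a collection $Z$ of pairs, let $N(K,W)$ be the number of $(x,R)\in Z$ with $K\subseteq x$ and $W\subseteq R$. Choose $Z$ maximal under inclusion subject to three conditions:
\begin{itemize}
\item all pairs in $Z$ are bad;
\item no two pairs in $Z$ have the same first entry;
\item $N(K,W)\le\theta(K,W)$ for all $K$ and $W$.
\end{itemize}
Call $(K,W)$ \emph{saturated} if $|K|\le s$, $|W|\le r$ and $N(K,W)>\theta(K,W)-1$. Define
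\[
E=\{x:(x,R)\in Z\text{ for some }R\},\qquad\DD=\{K\cup W:(K,W)\text{ is saturated}\}.
\]
Then $|E|=|Z|\le\theta(\emptyset,\emptyset)=n^{-\Delta}|\Omega|$, and the members of $\DD$ have size at most $s+r\le2a$. If $(x,R)$ is bad and $x\notin E$, then by maximality adding it to $Z$ would exceed some capacity. So some saturated $(K,W)$ has $K\subseteq x$ and $W\subseteq R$. It remains to bound $\sum_{D\in\DD}n^{-\tau|D|}$.

\begin{claim}\label{claim:K}
If $(K,W)$ is saturated, then $|K|>t$.
\end{claim}

\begin{proof}
Suppose that $|K|\le t$. Sort the $N(K,W)$ pairs of $Z$ that contain $(K,W)$ by the value of $f(x)$. Split them into a lower half $Z^-$ and an upper half $Z^+$. By \eqref{eq:capacity}, each half has at least $\theta(K,W)/3$ members.

For $(x',R')$ uniform in $Z^+$ and nonempty $T\subseteq P_j\setminus K$,
\[
\Pr(T\subseteq x')\le\frac{3\,\theta(K\cup T,W)}{\theta(K,W)}=3n^{-0.99|T|}.
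\]
So the family $F=\{x'\setminus K:(x',R')\in Z^+\}$ is $(0.99-t/L)$-spread, by \eqref{eq:params}.

In the same way, for $(x,R)$ uniform in $Z^-$ and nonempty $T$, we have $\Pr(T\subseteq R\setminus W)\le3n^{-0.96|T|}$. Condition on the most likely value $h\le r$ of $|R\setminus W|$. By Fact \ref{fact:spread}, the resulting family $H$ of sets $R\setminus W$ is $0.95$-spread.

We have $0.99-(2r+2t)/L\ge\sigma_0$. So Lemma \ref{lem:inherit} gives a pair $(x,R)\in Z^-$ for which the family
\[
F^*=\{x':(x',R')\in Z^+\text{ for some }R',\ \ (x'\setminus K)\sim(R\setminus W)\}
\]
is $\sigma_0$-spread over $K$. Let $x'\in F^*$, with $(x',R')\in Z^+$. Then $x'\sim W$, because $x'\sim R'$ and $W\subseteq R'$. Also $K\sim R$, because $K\subseteq x$ and $x\sim R$. Hence $x'\sim R$. Moreover $x'\in X$, and $f(x')\ge f(x)$ by the sorting. Thus $F^*$ is contained in the family \eqref{eq:good}, and $(x,R)$ is good. This contradicts $(x,R)\in Z$.
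\end{proof}

\begin{claim}\label{claim:W}
If $(K,W)$ is saturated, then $|W|\ge|K|/125$.
\end{claim}

\begin{proof}
The first entries in $Z$ are distinct members of $\Omega$. So \eqref{eq:capacity} and Lemma \ref{lem:cliques} give
\[
\tfrac12\theta(K,W)\le N(K,W)\le|\Omega|\,n^{-0.999|K|}.
\]
Therefore $0.96|W|\ge0.009|K|-\Delta-\log_n2$. By Claim \ref{claim:K}, $|K|>t=10^4\Delta$, so the right side is at least $0.008|K|$.
\end{proof}

Now count the saturated $(K,W)$ with $|K|=i$ and $|W|=w$. Each is contained in at least $\frac12\theta(\emptyset,\emptyset)n^{-0.99i-0.96w}$ pairs of $Z$. There are at most $\theta(\emptyset,\emptyset)$ pairs in $Z$, and each contains at most $a^{i+w}$ choices of $(K,W)$ with these sizes. So the count is at most $2a^{i+w}n^{0.99i+0.96w}$.

By the two claims we need only consider $t<i\le125w$. For such $i$ and $w$, the contribution to $\sum_Dn^{-\tau|D|}$ is at most
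\[
2\bigl(an^{10^{-5}}\bigr)^{i+w}n^{-0.03w}\le2\bigl(an^{10^{-5}}\bigr)^{126w}n^{-0.03w}\le n^{-0.028w}.
\]
Summing over $i$ and $w$, we conclude that
\[
\sum_{D\in\DD}n^{-\tau|D|}\le\sum_{w>t/125}125\,w\,n^{-0.028w}\le n^{-0.02t/125}\le n^{-\Delta}.
\]
This completes the proof of Lemma \ref{lem:core}, and with it the proofs of Theorems \ref{thm:dag} and \ref{thm:main}.\qed

\section{Backtracking and Planted Cliques}\label{sec:backtrack}

For a vertex set $U$, let $A(U)$ be the set of vertices outside $U$ that are adjacent to all of $U$. A clique $U$ extends by $k$ more vertices exactly when the induced graph $G[A(U)]$ has a $k$-clique.

\subsection{Starting from Any Small Clique}

\begin{theorem}\label{thm:backtrack}
Fix $\eta\in(0,1)$ and $C>0$. There is $c'>0$ such that a graph $G$ drawn from $\GG(n,1/2)$ satisfies the following w.h.p. For every vertex set $U$ with $|U|\le(1-\eta)\log n$ and every $1\le k\le C\log n$, every refutation of a $k$-clique formula of $G[A(U)]$ has length at least $n^{c'\log n}$.
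\end{theorem}

\begin{proof}
As in the expansion lemma of \cite{CMZ25}, Chernoff's bound and a union bound show that w.h.p.\ $|A(U)|\ge n^\eta/2$ for all such $U$. Fix $U$ and $k$, and condition on the edges that meet $U$. Then $G[A(U)]$ has law $\GG(n',1/2)$, where $n'=|A(U)|$. If $n'\ge n^\eta/2$, Theorem \ref{thm:main} applies with $L=\log n'$ and gives the claimed bound. It fails with probability at most $\exp(-(n^\eta/2)^{1/4})$, and there are only $n^{O(\log n)}$ choices of $U$ and $k$.
\end{proof}

\subsection{Starting from the Empty Clique}

The \emph{greedy algorithm} starts from the empty clique and repeatedly adds the lowest-numbered vertex adjacent to all vertices chosen so far.

\begin{theorem}\label{thm:planted}
Fix $\alpha\in(0,1)$ and let $u=\lceil\frac{1+\alpha}2\log n\rceil$. Let $G$ be obtained from $\GG(n,1/2)$ by planting a clique on $\lfloor n^\alpha\rfloor$ uniformly random vertices. Then w.h.p.\ the greedy algorithm makes at least $u$ steps, and the clique $U$ formed by its first $u$ vertices has the following properties.
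\begin{enumerate}
\item[(1)] The set $U\cup A(U)$ contains no planted vertex and no clique of size at least $3\log n$.
\item[(2)] For every $1\le k\le4\log n$, every refutation of a $k$-clique formula of $G[A(U)]$ has length $n^{\Omega(\log n)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
First run the greedy algorithm on the graph $G_0$ before planting, and take $\eta=(1-\alpha)/3$. By the expansion estimate in the previous proof, w.h.p.\ it makes at least $u$ steps. Let $U$ be its first $u$ vertices, and let $A_0$ be their common neighborhood in $G_0$. (If it stops earlier, let both sets be empty.) At each step, the edges from the new vertex to the current common neighborhood have not yet been exposed. Hence $\E|A_0|\le n2^{-u}$.

The planted set is independent of $G_0$, so it meets $U\cup A_0$ with probability at most $(u+n2^{-u})n^{\alpha-1}=o(1)$. When it does not, planting changes no edge that meets $U\cup A_0$. The greedy algorithm then makes the same first $u$ steps in $G$, and $G[A(U)]=G_0[A_0]$. Property (1) follows because w.h.p.\ $G_0$ has no clique of size at least $3\log n$. Property (2) is Theorem \ref{thm:backtrack} for $G_0$.
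\end{proof}

To interpret this, consider a depth-first maximum clique solver whose first $u$ branching decisions are greedy. Suppose that its incumbent is the largest clique it has met in the search. Suppose also that it closes a node only after proving, in resolution or cutting planes, that the node cannot improve on the incumbent. By (1), while the solver is below $U$ it meets no planted vertex, and its incumbent has size less than $3\log n$. By (2), it needs time $n^{\Omega(\log n)}$ to close $U$, whatever branching rules, cuts and learned clauses it uses. The assumption on the first descent matters: for $\alpha>1/2$, a vertex of largest degree already lies in the planted clique.

\section{Conclusion}

We have shown that resolution and cutting planes cannot certify the clique number of a random graph faster than exhaustive search, up to a constant factor in the exponent. The only property of the graph that the proof uses is small bias.

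The main question left open concerns larger $k$. For $\GG(n,1/2)$, our bound stops near $k=\log^2n$, because every party may hold a core and the union of the cores has to remain a clique. We expect length $n^{\Omega(\log n)}$ to be necessary even for ruling out a clique of size $n^\alpha$ with $\alpha<1/2$. Proving this would require control of the total core size across polynomially many parties. It would also be interesting to treat polynomial calculus, and to decide whether the lower bound holds for every Ramsey graph, as it does for resolution in the binary encoding \cite{LPRT17}.

\appendix
\section{Deferred Proofs}

\begin{proof}[Proof of Lemma \ref{lem:sb}]
Fix a block $V_i$ and a nonzero $\lambda$ supported on at most $L$ vertices. The vertices $w$ in the support contribute at most $L/|V_i|\le n^{-1/3}/2$ to the mean of $\chi_\lambda$ over $V_i$. For the other $w\in V_i$, the signs $\chi_\lambda(w)$ are uniform. They are also independent, since they depend on disjoint sets of labels. By Hoeffding's inequality, the required bound fails with probability at most $2\exp(-|V_i|n^{-2/3}/8)$. Here $|V_i|\ge n/(2\log^2n)$. There are at most $k(n2^b)^L=n^{O(\log n)}$ choices of $i$ and $\lambda$, so a union bound finishes the proof.
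\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cliques}]
Let $T$ be a set of at most $a$ vertices outside a block $V_i$. We have $\one[\{w\}\sim T]=p^{|T|}\sum_\lambda\chi_\lambda(w)$, where the sum runs over the $p^{-|T|}$ maps $\lambda$ supported in $T$. By $\psb$ and $p^{-a}\le n^{0.0001}$, the fraction of $V_i$ adjacent to all of $T$ is
\[
p^{|T|}\pm n^{-1/3}=p^{|T|}\bigl(1\pm n^{-1/4}\bigr).
\]
Now let $T$ be a clique, possibly empty, whose vertices lie in distinct chosen blocks. No other set is contained in a member of $\Omega$. Adding the missing vertices one at a time, we see that the number of members of $\Omega$ containing $T$ is
\[
\bigl(1\pm n^{-1/4}\bigr)^{s}\,p^{\binom s2-\binom{|T|}2}\prod_i|V_i|,
\]
where the product runs over the chosen blocks that $T$ misses. The case $T=\emptyset$ shows that $\Omega$ is nonempty. For nonempty $T$, the fraction of members of $\Omega$ that contain $T$ is therefore at most
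\[
2\bigl(2kp^{-a}/n\bigr)^{|T|}\le n^{-0.999|T|}.
\]
Taking $T$ to be a member of $\Omega$ gives $|\Omega|\ge n^{0.999s}$.
\end{proof}

\end{document}
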